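\documentclass[a4paper]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{remark}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\haf}{haf}
\DeclareMathOperator{\topc}{top}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\setcov}{sc}

\title{Counting matchings and computing permanents of non-rigid matrices in subexponential time}
\author{Claude}
\date{Autonomous unpublished manuscript}

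\begin{document}
\maketitle

\begin{abstract}
We show that the perfect matchings of an $n$-vertex graph with $n^{1+o(1)}$ edges can be counted in time $2^{o(n)}$. The methods that recently refuted the exponential-time hypothesis were known to reach such a bound up to average degree $2^{o(\sqrt{\log n})}$.

More generally, we compute in time $2^{o(n)}$ the permanent of every matrix that is given as the sum of a matrix with $n^{1+o(1)}$ nonzero entries and a matrix of rank $o(n)$, that is, of every matrix with a witness of non-rigidity in Valiant's sense. We obtain the same running time on dense graph classes of almost linear neighborhood complexity, for Toeplitz matrices, for counting exact covers by families of total size $n^{1+o(1)}$, and for Set Cover with sets of size $o(\log n)$.

All results follow from one algorithm, which works over every commutative ring. It places the rows and columns of the input in a Hamming space and, after a correction of low rank, sees only nonzero entries between nearby points.
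\end{abstract}

\section{Introduction}

Perfect matchings have been the test case for exact counting ever since Valiant proved that the permanent is $\#\mathrm{P}$-hard~\cite{Val79}. Ryser's formula~\cite{Rys63} evaluates an $n\times n$ permanent with $2^n\poly(n)$ operations, and Bj\"orklund~\cite{Bjo12} counts the perfect matchings of any $n$-vertex graph in time $2^{n/2}\poly(n)$. Very recently, Curticapean~\cite{Cur26} lowered the base for the permanent to $2-10^{-40}$.

Much of the work on this problem concerns restricted graph classes. Planar graphs admit a polynomial-time algorithm~\cite{Kas67}. On the other hand, the problem stays $\#\mathrm P$-hard on $3$-regular graphs~\cite{DL92} and, as shown by Curticapean, Dell, and Roth~\cite{CDR19}, on line graphs of bipartite graphs. The quantitative side of such results rested on the counting exponential-time hypothesis $\#\mathrm{ETH}$~\cite{DHMTW14}. It excludes time $2^{o(n)}$ already for graphs with $O(n)$ edges~\cite{Cur18}, and it underlies the running time lower bounds for $k$-matchings in~\cite{CDR19}. In October 2026, this hypothesis was refuted~\cite{Ant26,Ope26}; see Gaspers~\cite{Gas26} for a formally verified account.

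This reopens the question of which graph classes allow us to count matchings in subexponential time. We address it in two ways. First, we raise the admissible average degree to $n^{o(1)}$. Second, we show that the graph need not be sparse at all: it suffices that its adjacency matrix becomes sparse after subtracting a matrix of rank $o(n)$.

\subsection{Counting matchings in restricted graph classes}

\subsubsection{Graphs of subpolynomial average degree}

The algorithms that refute $\#\mathrm{ETH}$ save a factor in the \emph{description length} of a solution. A counting constraint satisfaction problem whose constraints read at most $B$ bits each and $L$ bits in total can be solved with $2^{O(L/\sqrt{\log(2+L/B)})}$ operations~\cite[Theorem~27]{Gas26}. With one bit per edge, this counts perfect matchings in time subexponential in the number of edges, as noted in~\cite{Cur26}. For a graph with $\Delta n$ edges and $\Delta\ge2$, a more economical encoding uses $O(n\log\Delta)$ bits. Koana, Kumabe, and Nederlof~\cite[Lemma~4.5]{KKN26} give such an encoding for set covers, and it leads to the exponent
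\[
  O\!\left(n\cdot\frac{\log\Delta}{\sqrt{\log n}}\right).
\]
This is $o(n)$ only if $\Delta=2^{o(\sqrt{\log n})}$, and a perfect matching cannot be described with substantially fewer bits in general. We avoid describing the matching and thereby move $\log\Delta$ under the square root. Throughout the paper, we write
\begin{equation}\label{eq:eta}
  \eta=\frac{\log(\Delta\log n)}{\log n}
  \qquad\text{and}\qquad
  \varphi(\eta)=\sqrt{\eta}\,\log^{3/2}(1/\eta)\,.
\end{equation}

\begin{theorem}\label{thm:sparse}
Let $G$ be a graph with $n$ vertices and at most $\Delta n$ edges, where $\Delta\ge1$ and $\eta\le1/2$. The number of $j$-matchings of $G$, for all $j$, can be computed deterministically in time $2^{O(\varphi(\eta)\,n)}$. In particular, the perfect matchings of graphs with $n^{1+o(1)}$ edges can be counted in time $2^{o(n)}$.
\end{theorem}

The theorem also applies to polynomial degrees: for every $c>1$ there is a $\gamma>0$ such that time $O(c^n)$ suffices for all graphs with $n^{1+\gamma}$ edges. For constant $\Delta$, the earlier bound is better than ours by a power of $\log\log n$ in the exponent.

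\subsubsection{Dense graph classes}

A graph class $\mathcal C$ has \emph{almost linear neighborhood complexity} if, for every $\gamma>0$, there is a constant $c_\gamma$ such that all $G\in\mathcal C$ and all nonempty $X\subseteq V(G)$ satisfy
\[
  \bigl|\{N(v)\cap X : v\in V(G)\}\bigr|\le c_\gamma|X|^{1+\gamma}.
\]
Examples are nowhere dense classes~\cite{EGK17}, classes of bounded twin-width~\cite{BKRTW22}, and monadically stable classes~\cite{DEM24}. The latter two kinds can contain graphs with $\Omega(n^2)$ edges.

\begin{theorem}\label{thm:classes}
The number of $j$-matchings, for all $j$, can be computed in time $2^{o(n)}$
\begin{enumerate}[label=(\roman*)]
\item on every graph class of almost linear neighborhood complexity, and
\item on graphs that are given together with an automorphism that has $o(n)$ cycles.
\end{enumerate}
\end{theorem}

\subsection{Permanents of non-rigid matrices}

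Valiant~\cite{Val77} proved that a matrix computed by a linear circuit of size $O(n)$ and depth $O(\log n)$ is \emph{not rigid}: for every $\gamma>0$, it is the sum of a matrix with $O(n^{1+\gamma})$ nonzero entries and a matrix of rank $o(n)$. Walsh--Hadamard matrices~\cite{AW17} and, over $\mathbb C$, Fourier and circulant matrices~\cite{DL20} later turned out to have such decompositions as well. We show that any such decomposition yields a fast algorithm for the permanent and for the \emph{hafnian}, the weighted number of perfect matchings.

We also treat a second classical measure of structure~\cite{KKM79}. The \emph{displacement rank} of an $n\times n$ matrix $A$ is the rank of $(A_{i,j}-A_{i-1,j-1})_{2\le i,j\le n}$. It is zero for Toeplitz matrices.

\begin{theorem}\label{thm:permanent}
For every $c>1$ there is a $\gamma>0$ such that the permanent of an integer $n\times n$ matrix~$A$, and its hafnian if $A$ is symmetric, can be computed in time $O(c^n)$ in both of the following cases:
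\begin{enumerate}[label=(\roman*)]
\item $A$ is given as $S+UW$, where $S$ has at most $n^{1+\gamma}$ nonzero entries and $U$ has at most $\gamma n$ columns.
\item $A$ has displacement rank at most $\gamma n$.
\end{enumerate}
\end{theorem}

We do not obtain a subexponential algorithm for \emph{all} permanents. That problem remains open, and Remark~\ref{rem:limit} explains why the decomposition we use does not exist for generic matrices.

\subsection{Exact covers and set covers}

Perfect matchings are exact covers by sets of size two, and our algorithm does not depend on this size. Koana, Kumabe, and Nederlof~\cite{KKN26} solve Set Cover in subexponential time for sets of size $o(\sqrt{\log n})$. Combining their sparsification with our algorithm extends the range to $o(\log n)$.

\begin{theorem}\label{thm:cover}\leavevmode
\begin{enumerate}[label=(\roman*)]
\item Let $\mathcal F$ be a family of nonempty subsets of an $n$-element universe with $\sum_{F\in\mathcal F}|F|\le\Delta n$, where $\Delta\ge1$ and $\eta\le1/2$. The subfamilies of $\mathcal F$ that partition the universe can be counted in time $2^{O(\varphi(\eta)\,n)}$.
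\item For every $c>1$ there is a $\gamma>0$ such that the minimum size of a set cover can be computed in time $O(c^n)$ for every family of sets of size at most $\gamma\log n$ over an $n$-element universe.
\end{enumerate}
\end{theorem}

\subsection{Top coefficients}

All of the above problems ask for the \emph{top coefficient} $\topc(F)$ of a polynomial $F$ in $x=(x_1,\dots,x_n)$, that is, for the coefficient of $x_1\cdots x_n$. For instance, $\per(A)=\topc\bigl(\prod_i(Ax)_i\bigr)$.

Let $R$ be a commutative ring. An \emph{instance} over $R$ consists of a matrix $A$ with $n$ columns, a partition of its rows into nonempty \emph{groups} $J$, and for each group a multilinear polynomial $f_J$ in $|J|$ variables, given by its coefficients. Writing $A_J$ for the submatrix formed by the rows in $J$, the \emph{value} of the instance is
\[
  \topc\Bigl(\prod_J f_J(A_Jx)\Bigr).
\]
A matrix is \emph{$B$-blocked} if its rows and columns are distributed among blocks, each with at most $B$ rows and at most $B$ columns, such that the row and the column of every nonzero entry lie in the same block. Our main technical result reads as follows.

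\begin{theorem}\label{thm:main}
There is an absolute constant $C$ for which the following holds. Let $0<\eps\le1/2$, $d\ge1$, $\Delta\ge1$, and $k\le n$ satisfy
\begin{equation}\label{eq:condition}
  \log k\ \ge\ C\,d^2\,\eps^{-2}\log(1/\eps)\,\log(d\Delta/\eps)\,.
\end{equation}
Consider an instance over a commutative ring whose groups have size at most $n/k$ and whose matrix is given as
\[
  A=A_1\cdots A_d+UW,
\]
where each $A_i$ is $(n/k)$-blocked and has at most $\Delta n$ rows and at most $\Delta n$ columns, and $U$ has at most $\eps n$ columns. Then the value of the instance can be computed with $2^{O(\eps\log(1/\eps)\,n)}$ operations.
\end{theorem}

The proof has two steps. In \S\ref{sec:short}, we label the rows and columns with points of a Hamming space $[q]^K$. We then write $A$ as a matrix of rank $O(\eps n)$ plus a matrix whose nonzero entries only join labels at distance at most $\eps K$. In \S\ref{sec:top}, we absorb the low-rank part into the coefficient ring. Each remaining term uses at most $n$ matrix entries, so for some coordinate of the Hamming space, at most $\eps n$ of these entries join labels that differ there. Dynamic programming along this coordinate needs few states.

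The width $\Delta$ matters in one place only. We correct a matrix of dimension $\Delta n$ and need the correction to have rank $\eps n$. The relative rank decays like $\exp(-\delta^2/2K)$ in the permitted distance $\delta$, so the width costs us just $\delta\approx\sqrt{K\log(\Delta/\eps)}$. The dynamic program never sees the width, because its states are subsets of the original $n$ columns. This is the source of the improvement over encodings into bits, and it is what allows $\Delta=k^{o(1)}$. For constant $\Delta$, which is the case in Theorem~\ref{thm:permanent}(ii), we expect that a suitable encoding would give a subexponential bound as well.

Several ingredients are borrowed. Approximating a product of commuting involutions by a polynomial of low degree, up to an error of low rank, is the idea behind the non-rigidity theorem of Alman and Williams~\cite{AW17}. It also drives one of the refutations of ETH~\cite{Ope26}, as described in~\cite[Remark~9]{Gas26}. Our treatment of the low-rank part follows Barvinok's algorithm for permanents of low rank~\cite{Bar96}. The choice of a cheap coordinate is an averaging argument in the style of Baker~\cite{Bak94}, and a second-moment grouping similar to Lemma~\ref{lem:balance} appears in~\cite[Lemma~10]{Gas26}. Our proofs do not invoke the refutations of ETH.

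\section{Preliminaries}\label{sec:prelims}

Logarithms are binary unless written as $\ln$, and $[n]=\{1,\dots,n\}$. We assume that $n$ is larger than a suitable constant. A problem is solvable in time $2^{o(n)}$ if it is solvable in time $O(c^n)$ for every fixed $c>1$. We write $\binom{n}{\le s}=\sum_{i\le s}\binom ni$ and use the bound $\binom{n}{\le\gamma n}\le(e/\gamma)^{\gamma n}$ for $0<\gamma\le1$.

Rings are commutative and have an identity. An \emph{operation} is an addition, subtraction, or multiplication in the ring, or an elementary bookkeeping step. Numbers in the input have $\poly(n)$ bits. In our applications, the matrices are rational and the polynomials $f_J$ have integer coefficients. Every intermediate value is then an integer polynomial in the entries of the matrices, with degree and coefficient length $\poly(n)$. Hence each operation takes time $\poly(n)$.

For $X\subseteq[n]$, let $x^X=\prod_{v\in X}x_v$. We write $F\equiv F'$ if two polynomials agree modulo the ideal generated by $x_1^2,\dots,x_n^2$. In this case, $\topc(F)=\topc(F')$. For a tuple $\zeta=(\zeta_1,\dots,\zeta_\rho)$ and $\alpha\in\N^\rho$, we let $\zeta^\alpha=\prod_t\zeta_t^{\alpha_t}$, $\alpha!=\prod_t\alpha_t!$, and $|\alpha|=\sum_t\alpha_t$. The coefficient of $\zeta^\alpha$ in $F$ is denoted by $[\zeta^\alpha]F$.

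We use Hoeffding's inequality~\cite{Hoe63}: a binomial random variable with $K$ trials exceeds its mean by at least $u$ with probability at most $\exp(-2u^2/K)$, and the same holds for deviations below the mean.

\section{Short matrices and low-rank corrections}\label{sec:short}

Throughout this section and the next, we fix integers $q\ge2$ and $K\ge1$. We let $\Omega=[q]^K$ and $Q=|\Omega|$. The \emph{distance} of two elements of $\Omega$ is the number of coordinates in which they differ.

\begin{definition}
A matrix is \emph{labeled} if each row and each column carries a label from $\Omega$. A labeled matrix is \emph{$\delta$-short} if, for every nonzero entry, the labels of its row and its column have distance at most $\delta$. A \emph{$(\delta,\rho)$-decomposition} of a labeled matrix $A$ is a representation $A=S+UW$ in which $S$ is $\delta$-short and $U$ has at most $\rho$ columns.
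\end{definition}

Submatrices inherit decompositions. So do products, as the next fact shows.

\begin{fact}\label{fact:product}
Let $A=S+UW$ and $A'=S'+U'W'$ be a $(\delta,\rho)$-decomposition and a $(\delta',\rho')$-decomposition, where the column labels of $A$ are the row labels of $A'$. By the triangle inequality,
\[
  AA'=SS'+(SU')W'+U(WA')
\]
is a $(\delta+\delta',\rho+\rho')$-decomposition.
\end{fact}

\subsection{The swap matrix}

Let $P$ be the permutation matrix with rows and columns indexed by $\Omega\times\Omega$ that maps $(a,b)$ to $(b,a)$. We give the row and the column with index $(a,b)$ the label $a$. Thus $P$ has nonzero entries between all pairs of labels. Nevertheless, it is close in rank to a short matrix.

\begin{lemma}\label{lem:swap}
For every integer $\delta$ with $0\le\delta\le K$, the matrix $P$ has a $(\delta,\rho)$-decomposition over $\Z$ with $\rho=2Q^2\exp(-\delta^2/2K)$. It can be computed in time $\poly(Q)$.
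\end{lemma}

\begin{proof}
For $i\in[K]$, let $\sigma_i$ be the permutation matrix that exchanges the coordinates $a_i$ and $b_i$ of $(a,b)$. These matrices commute, they are $1$-short, and $P=\sigma_1\cdots\sigma_K$. The integer matrix
\[
  E_j=\sum_{\substack{Y\subseteq[K]\\|Y|=j}}\ \prod_{i\in Y}(I-\sigma_i)
\]
is $j$-short.

We identify $\Q^{\Omega\times\Omega}$ with the $K$-th tensor power of $\Q^{q\times q}$, so that $\sigma_i$ transposes the $i$-th factor. Each factor is the direct sum of its symmetric and its antisymmetric matrices. The latter make up the fraction $p=(q-1)/2q$ of the dimension. Let $\mathcal V_w$ be the sum of those tensor products of the two subspaces that have exactly $w$ antisymmetric factors. The whole space is the direct sum of $\mathcal V_0,\dots,\mathcal V_K$, and
\[
  \dim\mathcal V_w=Q^2\binom Kw p^w(1-p)^{K-w}.
\]
On $\mathcal V_w$, the matrix $P$ acts as the scalar $(-1)^w$, and $E_j$ acts as the scalar $2^j\binom wj$.

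Let $u=\lceil pK-\delta/2\rceil$ and define
\[
  S=(-1)^u\sum_{j=0}^{\delta}(-1)^j\sum_{i=0}^{j}2^{j-i}\binom{-u}{j-i}E_i\,.
\]
This is a $\delta$-short integer matrix. By Vandermonde's identity, it acts on $\mathcal V_w$ as the scalar
\[
  (-1)^u\sum_{j=0}^{\delta}(-2)^j\binom{w-u}{j}\,.
\]
If $0\le w-u\le\delta$, the binomial theorem shows that this scalar is $(-1)^u(1-2)^{w-u}=(-1)^w$. Hence $P-S$ vanishes on $\mathcal V_w$ whenever $|w-pK|\le\delta/2$. By Hoeffding's inequality, the remaining spaces have total dimension at most $2Q^2\exp(-\delta^2/2K)$, which bounds the rank of $P-S$.

Finally, let the columns of $U$ form a basis of the lattice generated by the columns of $P-S$. Then $P-S=UW$ for an integer matrix $W$. Both matrices can be computed in polynomial time from the Hermite normal form~\cite{KB79}.
\end{proof}

Since the decomposition is integral, it is valid over every ring. We use it to pass from one labeling of an index set to another.

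\begin{lemma}\label{lem:relabel}
Let $\lambda,\lambda'\colon Y\to\Omega$ be labelings of a finite set $Y$ such that, for all $a,b\in\Omega$, at most $t$ elements $y$ satisfy $\lambda(y)=a$ and $\lambda'(y)=b$. Let $\delta$ and $\rho$ be as in Lemma~\ref{lem:swap}. Then the identity matrix on $Y$, with row labels $\lambda$ and column labels $\lambda'$, has a $(\delta,t\rho)$-decomposition that can be computed in polynomial time.
\end{lemma}

\begin{proof}
Choose numbers $s(y)\in[t]$ such that $y\mapsto(\lambda(y),\lambda'(y),s(y))$ is injective. The direct sum of $t$ copies of $P$ is indexed by $\Omega\times\Omega\times[t]$ and has a $(\delta,t\rho)$-decomposition. For each $y\in Y$, select its row $(\lambda(y),\lambda'(y),s(y))$, which has label $\lambda(y)$, and its column $(\lambda'(y),\lambda(y),s(y))$, which has label $\lambda'(y)$. The entry in the row of $y$ and the column of $y'$ is $1$ if $y=y'$ and $0$ otherwise. So the selected submatrix is the required labeled identity matrix.
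\end{proof}

\subsection{Blocked matrices}

A blocked matrix is $0$-short if we label it block by block. To connect such a labeling to a given one via Lemma~\ref{lem:relabel}, we need the two labelings to look independent. A greedy procedure achieves this.

\begin{lemma}\label{lem:balance}
Given integer vectors $w_1,\dots,w_m$, we can compute in polynomial time a map $g\colon[m]\to\Omega$ such that every $a\in\Omega$ satisfies
\[
  \Bigl\|\sum_{j:\,g(j)=a}w_j-\frac1Q\sum_{j=1}^m w_j\Bigr\|_2^2\ \le\ \sum_{j=1}^m\|w_j\|_2^2\,.
\]
\end{lemma}

\begin{proof}
We process the vectors in order. For $a\in\Omega$, let $y_a$ be the sum of the vectors assigned to $a$ so far, minus $1/Q$ times the sum of all vectors processed so far. Then $\sum_ay_a=0$. Assigning the next vector $w$ to $a$ increases $\sum_b\|y_b\|_2^2$ by $2\langle y_a,w\rangle+(1-1/Q)\|w\|_2^2$. Since $\sum_a\langle y_a,w\rangle=0$, we can choose $a$ with $\langle y_a,w\rangle\le0$. At the end, we have $\sum_b\|y_b\|_2^2\le\sum_j\|w_j\|_2^2$.
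\end{proof}

We call a labeling \emph{$N$-spread} if it uses each label at most $2N/Q$ times.

\begin{lemma}\label{lem:blocked}
Let $M$ be a $B$-blocked matrix with at most $N$ rows and at most $N$ columns, where $2BQ^4\le N$. Let $\delta$ be an integer with $0\le\delta\le K$. Given an $N$-spread labeling of the columns, we can compute with $\poly(N)$ operations
\begin{itemize}
\item an $N$-spread labeling of the rows that is constant on each block, and
\item a $\bigl(\delta,\,6N\exp(-\delta^2/2K)\bigr)$-decomposition of $M$ with respect to these labelings.
\end{itemize}
\end{lemma}

\begin{proof}
With block $j$ we associate a vector $w_j$ with $Q+1$ coordinates. For each $b\in\Omega$, one coordinate counts the columns of the block that have label $b$. The last coordinate counts the rows of the block. If the block has $r_j$ rows and $c_j$ columns, then $\|w_j\|_2^2\le B(c_j+r_j)$. Thus
\[
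  \sum_j\|w_j\|_2^2\le2BN\le N^2/Q^4.
\]
Let $g$ be the map from Lemma~\ref{lem:balance}. For each $a\in\Omega$, every coordinate of $\sum_{g(j)=a}w_j$ exceeds the corresponding coordinate of $\frac1Q\sum_jw_j$ by at most $N/Q^2$.

We give the rows of block $j$ the label $g(j)$, and we give its columns $g(j)$ as a \emph{new} label. Each label is used for at most $N/Q+N/Q^2\le2N/Q$ rows. For all $a,b\in\Omega$, at most $2N/Q^2+N/Q^2=3N/Q^2$ columns have new label $a$ and old label $b$.

Now write $M=M\cdot I$. The first factor carries the new column labels and is $0$-short. The second factor carries the new labels on its rows and the old labels on its columns. Lemma~\ref{lem:relabel} applies to it with $t=\lfloor3N/Q^2\rfloor$, and Fact~\ref{fact:product} completes the proof.
\end{proof}

\section{Computing top coefficients}\label{sec:top}

We now show that a decomposition of the matrix suffices to evaluate an instance, and then we prove Theorem~\ref{thm:main}.

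\subsection{Instances with a decomposition}

\begin{proposition}\label{prop:evaluate}
Consider an instance whose matrix $A$ has $N$ rows and $n$ columns and is given with a labeling and a $(\delta,\rho)$-decomposition, where $\rho$ is an integer. Suppose that
\begin{itemize}
\item each group has at most $B$ rows, all with the same label, and
\item for all $i\in[K]$ and $c\in[q]$, at most $n'$ columns have a label whose $i$-th coordinate is $c$.
\end{itemize}
Let $s=\lfloor\delta n/K\rfloor$ and $D=\binom{n+\rho}{\rho}^2(n+1)^K$. Then the value of the instance can be computed with
\[
  2^{B+n'}\binom{n}{\le s}^2D^2\cdot\poly(n,N,\rho,q,K)
\]
operations.
\end{proposition}

\begin{proof}
Let $A=S+UW$, where we may assume that $U$ has exactly $\rho$ columns. We introduce indeterminates $\xi=(\xi_1,\dots,\xi_\rho)$ and $\zeta=(\zeta_1,\dots,\zeta_\rho)$, and we define
\[
  G(x,\xi)=\prod_Jf_J(S_Jx+U_J\xi)
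  \qquad\text{and}\qquad
  \ell_v=\sum_{r=1}^{\rho}W_{r,v}\,\zeta_r\quad\text{for }v\in[n].
\]
The value of the instance is $\topc(G(x,Wx))$. The first claim replaces the substitution $\xi=Wx$ by factors that involve a single variable $x_v$ each.

\begin{claim}\label{claim:lowrank}
We have
\[
  \topc\bigl(G(x,Wx)\bigr)=\sum_{|\alpha|\le n}\alpha!\cdot[\xi^\alpha\zeta^\alpha]\,\topc\Bigl(G(x,\xi)\prod_{v=1}^n(1+x_v\ell_v)\Bigr).
\]
\end{claim}

\begin{proof}
Let $\alpha\in\N^\rho$ and $X\subseteq[n]$. The coefficient of $x^X$ in $(Wx)^\alpha=\prod_r\bigl(\sum_vW_{r,v}x_v\bigr)^{\alpha_r}$ is
\[
  \alpha!\sum_{h}\prod_{v\in X}W_{h(v),v}\ =\ \alpha!\cdot[\zeta^\alpha]\prod_{v\in X}\ell_v\,,
\]
where $h$ ranges over the maps $X\to[\rho]$ that take each value $r$ exactly $\alpha_r$ times. Hence
\[
  (Wx)^\alpha\equiv\alpha!\cdot[\zeta^\alpha]\prod_{v=1}^n(1+x_v\ell_v)\,,
\]
and the right side is zero if $|\alpha|>n$. Multiply this congruence by $[\xi^\alpha]G(x,\xi)$ and sum over all~$\alpha$.
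\end{proof}

Next, we record in which coordinates the entries of $S$ change the label. Let $t_1,\dots,t_K$ be further indeterminates. We obtain $S(t)$ from $S$ by multiplying each entry with the product of those $t_i$ for which the labels of its row and its column differ in coordinate $i$. Let
\begin{equation}\label{eq:H}
  H=\topc\Bigl(\prod_Jf_J\bigl(S(t)_Jx+U_J\xi\bigr)\prod_{v=1}^n(1+x_v\ell_v)\Bigr)\ \in\ R[\xi,\zeta,t]\,.
\end{equation}
Setting all $t_i=1$ in $H$ gives the top coefficient on the right side of Claim~\ref{claim:lowrank}.

\begin{claim}\label{claim:cheap}
In every monomial of $H$, all $t_i$ have exponent at most $n$, and some $t_i$ has exponent at most $s$.
\end{claim}

\begin{proof}
Expand the product in~\eqref{eq:H}. A term that contributes to the top coefficient contains exactly $n$ occurrences of $x$-variables. Since $S$ is $\delta$-short, each occurrence brings along at most $\delta$ distinct $t$-variables, and $t$-variables arise in no other way. So each exponent is at most $n$, and the $K$ exponents sum to at most $\delta n$.
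\end{proof}

For $i\in[K]$, let $R_i$ be the quotient of $R[\xi,\zeta,t]$ by the ideal that is generated by $t_i^{s+1}$, by $t_1^{n+1},\dots,t_K^{n+1}$, and by all monomials of degree $n+1$ in $\xi$ or of degree $n+1$ in $\zeta$. An element of $R_i$ is a vector of at most $D$ coefficients. Let $H_i$ be the image of $H$ in $R_i$. By Claim~\ref{claim:cheap}, every nonzero coefficient of $H$ that is needed for Claim~\ref{claim:lowrank} can be read off from some $H_i$.

To compute $H_i$, we sort the factors in~\eqref{eq:H} by the $i$-th coordinate. For $c\in[q]$, let $V_c\subseteq[n]$ be the set of columns whose label has $i$-th coordinate $c$. Let $V_{<c}$ and $V_{>c}$ be the unions of the sets $V_{c'}$ with $c'<c$ and with $c'>c$, respectively. The factor $1+x_v\ell_v$ has \emph{class} $c$ if $v\in V_c$. The factor of a group $J$ has class $c$ if the common label of its rows has $i$-th coordinate $c$. By construction, the following holds:
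\begin{equation}\label{eq:marked}
  \text{In a factor of class $c$, each occurrence of $x_v$ with $v\notin V_c$ is multiplied by $t_i$.}
\end{equation}

\bigskip
\noindent{\sffamily\bfseries Algorithm A} (\emph{Top coefficient}) \emph{Given an instance with a decomposition, this algorithm computes its value.}
\begin{description}[leftmargin=2.2em,labelwidth=1.7em,labelsep=.5em]
\item[A1] For each $i\in[K]$, perform A2--A4 over the ring $R_i$, modulo $x_1^2,\dots,x_n^2$.
\item[A2] Set $\Phi\leftarrow1$.
\item[A3] For $c=1,\dots,q$: Delete from $\Phi$ all terms $x^X$ with $|V_{<c}\setminus X|>s$. Then multiply $\Phi$ by the factors of class $c$, one at a time.
\item[A4] Store $\topc(\Phi)$. [This is $H_i$.]
\item[A5] For all $\alpha\in\N^\rho$ with $|\alpha|\le n$ and all $e\in\{0,\dots,n\}^K$ with $\min_ie_i\le s$, take the first $i$ with $e_i\le s$ and read the coefficient of $\xi^\alpha\zeta^\alpha t^e$ in $H_i$. Multiply it by $\alpha!$, and output the sum of all these products.
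\end{description}

The deletions in A3 do not change the result of A4. Indeed, consider a term $x^X$ that is deleted in round $c$. To reach the top monomial, the remaining factors would have to supply more than $s$ variables from $V_{<c}$. All remaining factors have class at least $c$. By~\eqref{eq:marked}, the contribution of the term is therefore divisible by $t_i^{s+1}$, which is zero in $R_i$. So A4 stores $H_i$, and by Claims~\ref{claim:lowrank} and~\ref{claim:cheap}, the output of A5 is the value of the instance.

It remains to bound the cost. To multiply $\Phi$ by the factor of a group $J$, we go through the at most $2^B$ monomials of $f_J$. For each of them, we multiply $\Phi$ successively by at most $B$ polynomials that are affine in $x$, and we add up the results. Let $x^X$ be a term with nonzero coefficient in any polynomial that arises in round $c$ after the deletion. We have $|V_{<c}\setminus X|\le s$, because multiplication only enlarges the sets $X$. We also have $|X\cap V_{>c}|\le s$ by~\eqref{eq:marked}, because only factors of class at most $c$ have been used so far. Hence there are at most $2^{n'}\binom{n}{\le s}^2$ such terms. One multiplication by an affine polynomial needs $O(n)$ operations in $R_i$ per term, and each of them amounts to $O(D^2)$ operations in $R$. This gives the claimed bound.
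\end{proof}

\subsection{Products of blocked matrices}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We choose
\[
  q=\Bigl\lceil\frac1\eps\Bigr\rceil,\qquad
  \theta=\Bigl\lceil\log\frac{6(d+1)\Delta}{\eps}\Bigr\rceil,\qquad
  \delta=\Bigl\lceil\frac{4(d+1)\theta}{\eps}\Bigr\rceil,\qquad
  K=\Bigl\lceil\frac{(d+1)\delta}{\eps}\Bigr\rceil.
\]
Then $\log Q=K\log q=O\bigl(d^2\eps^{-2}\log(1/\eps)\log(d\Delta/\eps)\bigr)$. We fix the constant $C$ such that~\eqref{eq:condition} implies $2Q^4\le k$. With $B=n/k$ and $N=\Delta n$, we then have $2BQ^4\le N$. Moreover, $K\le2(d+1)\delta/\eps$ yields $\delta^2/2K\ge\theta$, and so
\begin{equation}\label{eq:rank}
  6N\exp(-\delta^2/2K)\le6\Delta n\cdot2^{-\theta}\le\frac{\eps n}{d+1}\,.
\end{equation}

Distribute the labels as evenly as possible over the $n$ columns of $A$. Since $Q\le n$, each label is used at most $2n/Q$ times, so this labeling is $N$-spread. Let $A_0$ be the identity matrix on the rows of $A$, with the groups as its blocks. We apply Lemma~\ref{lem:blocked} to $A_d,A_{d-1},\dots,A_0$ in this order, each time using the row labels of one matrix as the column labels of the next. By~\eqref{eq:rank} and Fact~\ref{fact:product}, we obtain a $((d+1)\delta,\eps n)$-decomposition of $A_0A_1\cdots A_d$, in which the rows of each group share a label. Adding $UW$ gives an $(\eps K,2\eps n)$-decomposition of $A$.

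Now we apply Proposition~\ref{prop:evaluate}. Its parameters satisfy
\[
  B\le n/q\le\eps n,\qquad n'\le2n/q\le2\eps n,\qquad s\le\eps n,\qquad\rho\le2\eps n\le n.
\]
Hence $\binom{n}{\le s}\le(e/\eps)^{\eps n}$ and $\binom{n+\rho}{\rho}\le\binom{2n}{\le2\eps n}\le(e/\eps)^{2\eps n}$. Finally, we have
\[
  \max\{d,\theta,\eps^{-2}\}\le K\le\log Q\le\log n\,.
\]
This shows that $\Delta\le n$ and $\eps\ge1/\sqrt{\log n}$. So the factor $(n+1)^K$ and all polynomial factors are bounded by $2^{O(\eps n)}$. In total, we use $2^{O(\eps\log(1/\eps)n)}$ operations.
\end{proof}

Sparse matrices are essentially products of two blocked matrices, which gives the following special case. Recall $\eta$ and $\varphi$ from~\eqref{eq:eta}.

\begin{corollary}\label{cor:sparse}
Let $\Delta\ge1$ and $\eta\le1/2$. Consider an instance whose groups have size at most $\sqrt n$ and whose matrix is given as $S+UW$. Suppose that $S$ has at most $3\Delta n$ rows and at most $3\Delta n$ nonzero entries, and that $U$ has at most $\sqrt\eta\,n$ columns. Then the value of the instance can be computed with $2^{O(\varphi(\eta)\,n)}$ operations.
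\end{corollary}

\begin{proof}
Let $\eps=C_1\sqrt{\eta\log(1/\eta)}$, where $C_1\ge2$ is a constant with $C_1^2\ge32C$. If $\eps>1/2$, then $\varphi(\eta)$ is bounded below by a positive constant. In this case, we multiply out all factors modulo $x_1^2,\dots,x_n^2$, using $2^{O(n)}$ operations. So let $\eps\le1/2$. Then $\eta\le1/16$ and $\Delta\le n^{1/16}$. We also have $\eps\ge2\sqrt\eta\ge2/\sqrt{\log n}$.

At most $3\Delta\sqrt n$ rows and at most $3\Delta\sqrt n$ columns of $S$ contain more than $\sqrt n$ nonzero entries. We move them into the low-rank part. The matrix $U$ then has at most $\sqrt\eta\,n+6\Delta\sqrt n\le\eps n$ columns. The rest of $S$ is a product $A_1A_2$ whose inner indices are the positions $(a,v)$ of its nonzero entries: we set $A_1[a,(a,v)]=S_{a,v}$ and $A_2[(a,v),v]=1$, and all other entries are zero. Both factors are $\sqrt n$-blocked.

We apply Theorem~\ref{thm:main} with $d=2$, $k=\sqrt n$, and $3\Delta$ in place of $\Delta$. We have $\log(1/\eps)\le\log(1/\eta)$ and $\log(6\Delta/\eps)\le4\log(\Delta\log n)=4\eta\log n$. So the right side of~\eqref{eq:condition} is at most $16C\log n/C_1^2\le\log k$, as required. The bound follows from $\eps\log(1/\eps)\le C_1\varphi(\eta)$.
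\end{proof}

\begin{remark}\label{rem:limit}
Generic square matrices have no useful decomposition. Suppose that each label is used for at most $2n/Q$ columns, and let $\delta\le K/4$. By Hoeffding's inequality, each row is within distance $\delta$ of at most $2ne^{-K/8}$ columns. The complex $n\times n$ matrices that have a $(\delta,\rho)$-decomposition for some such labeling therefore lie in finitely many varieties of dimension at most $2\rho n+2n^2e^{-K/8}$. This is less than $n^2$ if $\rho\le n/4$ and $K\ge12$.
\end{remark}

\section{Matchings, permanents, and covers}\label{sec:applications}

In this section, we derive Theorems~\ref{thm:sparse}--\ref{thm:cover}. The permanent of $A$ is the value of the instance with matrix $A$, singleton groups, and $f_J(y)=y$. For matchings in general graphs, we use groups of size two. If $A$ is a symmetric $n\times n$ matrix, let
\[
  m_j(A)=\sum_M\prod_{uv\in M}A_{u,v}\,,
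\]
where $M$ ranges over the $j$-matchings of the complete graph on $[n]$. For even $n$, we have $\haf(A)=m_{n/2}(A)$.

\begin{fact}\label{fact:matchings}
Let $A$ be symmetric and let $\mu$ be a scalar. Consider the instance with the $2n\times n$ matrix $\binom IA$ in which, for each $v\in[n]$, the $v$-th rows of $I$ and of $A$ form a group with polynomial $f(y,y')=1+\mu y+yy'$. Its value is $\sum_j2^jm_j(A)\,\mu^{n-2j}$.
\end{fact}

\begin{proof}
We have
\[
  1+\mu x_v+x_v(Ax)_v\equiv(1+\mu x_v)\prod_{u\ne v}(1+A_{v,u}x_vx_u)\,.
\]
So the product over all $v$ is congruent to $\prod_v(1+\mu x_v)\prod_{u<v}(1+2A_{u,v}x_ux_v)$. A contribution to the top coefficient selects the factors of a matching together with the factors of its unmatched vertices.
\end{proof}

For an integer matrix $A$, we can thus obtain all numbers $m_j(A)$ by interpolation from the instances with $\mu=0,\dots,n$.

\subsection{Sparse and non-rigid matrices}

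\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
If $A$ is the adjacency matrix of $G$, then $\binom IA$ has $2n$ rows and at most $n+2\Delta n\le3\Delta n$ nonzero entries. Apply Fact~\ref{fact:matchings} and Corollary~\ref{cor:sparse}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:permanent}(i)]
Let $\Delta=n^\gamma$. For large $n$, we have $\gamma\le\eta\le2\gamma$, and so $\gamma n\le\sqrt\eta\,n$. Corollary~\ref{cor:sparse} applies to $A=S+UW$ and to $\binom IA=\binom IS+\binom0UW$. Since $\varphi(\eta)$ tends to $0$ with $\eta$, the running time is $O(c^n)$ if $\gamma$ is small enough. For symmetric $A$, we obtain all numbers $m_j(A)$ in this time.
\end{proof}

For classes of almost linear neighborhood complexity, a decomposition can be found greedily. The analysis is the sampling argument of Dudley~\cite{Dud78}.

\begin{proof}[Proof of Theorem~\ref{thm:classes}(i)]
Let $c>1$, and let $\gamma<1$ be as in Theorem~\ref{thm:permanent}(i). Given $G$, compute a maximal set $Y$ of vertices whose neighborhoods pairwise differ in more than $n^\gamma$ elements. For each vertex $v$, choose a vertex $y(v)\in Y$ whose neighborhood differs from $N(v)$ in at most $n^\gamma$ elements. Let $W$ consist of the rows of the adjacency matrix $A$ that belong to $Y$, and let $U$ be the $0/1$ matrix that selects row $y(v)$ for each $v$. Then $A-UW$ has at most $n^{1+\gamma}$ nonzero entries.

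It remains to bound $|Y|$. Draw $\lceil2n^{1-\gamma}\ln n\rceil$ vertices independently and uniformly at random, and let $X$ be the resulting set. Two distinct vertices of $Y$ have the same neighborhood in $X$ with probability at most $n^{-2}$. So for some choice of $X$, all vertices of $Y$ have distinct neighborhoods in $X$. It follows that
\[
  |Y|\le c_\gamma\bigl(3n^{1-\gamma}\ln n\bigr)^{1+\gamma}=o(n)\,.
\]
Thus the algorithm of Theorem~\ref{thm:permanent}(i) applies for all large $n$.
\end{proof}

\subsection{Matrices of small displacement rank}

A matrix of small displacement rank is close in rank to a matrix that consists of small Toeplitz submatrices. Those can be factored simultaneously by evaluation and interpolation.

\begin{lemma}\label{lem:displacement}
Let $A$ be a rational $n\times n$ matrix of displacement rank $r$, and let $k$ be a positive integer with $2k^2\le n$. In polynomial time, we can write $A=A_1A_2A_3+UW$ over $\Q$, where each $A_i$ is $(n/k)$-blocked with at most $2n$ rows and at most $2n$ columns, and $U$ has at most $k(r+2)$ columns.
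\end{lemma}

\begin{proof}
Let $m=\lfloor n/k\rfloor$. We move the last $n-km$ rows and columns into the low-rank part, which adds less than $2k$ to its rank. We index the other rows and columns, in their order, by the pairs $(a,i)\in[m]\times\{0,\dots,k-1\}$. Define
\[
  T[(a,i),(b,j)]=A[(a,i-h),(b,j-h)]\qquad\text{with }h=\min\{i,j\}.
\]
This entry depends only on $a$, $b$, and $i-j$, and we denote it by $T_{a,b}(i-j)$. By telescoping, $A-T=\sum_{h=0}^{k-2}D_h$ holds on these indices, where
\[
  D_h[(a,i),(b,j)]=A[(a,i-h),(b,j-h)]-A[(a,i-h-1),(b,j-h-1)]
\]
if $i,j>h$, and all other entries of $D_h$ are zero. Each $D_h$ is a submatrix of $(A_{i,j}-A_{i-1,j-1})_{i,j}$, padded with zeros. So $A-T$ has rank at most $kr$.

For all $a,b\in[m]$, there are rational numbers $c_{a,b,z}$ such that
\[
  T_{a,b}(e)=\sum_{z=1}^{2k-1}c_{a,b,z}\,z^e\qquad\text{for all integers $e$ with }|e|<k,
\]
because the matrix of this linear system is a Vandermonde matrix with scaled columns. Therefore $T=A_1A_2A_3$, where
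\[
  A_1[(a,i),(a,z)]=z^i,\qquad A_2[(a,z),(b,z)]=c_{a,b,z},\qquad A_3[(b,z),(b,j)]=z^{-j},
\]
and all other entries are zero. The inner dimension is $m(2k-1)\le2n$. The matrices $A_1$ and $A_3$ are $(2k-1)$-blocked, and $A_2$ is $m$-blocked. Both numbers are at most $n/k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:permanent}(ii)]
Fix $\eps$ such that the bound in Theorem~\ref{thm:main} yields time $O(c^n)$. Fix an integer $k$ that satisfies~\eqref{eq:condition} for $d=4$ and $\Delta=3$, and let $\gamma\le\eps/2k$. For large $n$, Lemma~\ref{lem:displacement} gives $A=A_1A_2A_3+UW$, where $U$ has at most $\eps n$ columns. Theorem~\ref{thm:main} then computes the permanent. For the numbers $m_j(A)$, we apply it to
\[
  \binom IA=(I\oplus A_1)(I\oplus A_2)(I\oplus A_3)\binom II+\binom0UW. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:classes}(ii)]
Number the vertices cycle by cycle, following the automorphism within each cycle. The adjacency matrix then satisfies $A_{i,j}=A_{i-1,j-1}$ unless $i$ or $j$ is the first vertex of its cycle. So its displacement rank is at most twice the number of cycles, and the algorithm of Theorem~\ref{thm:permanent}(ii) applies.
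\end{proof}

\subsection{Exact covers and set covers}

For a family $\mathcal F$ of subsets of $[n]$, we use the matrix that has one row for each pair $(F,v)$ with $v\in F\in\mathcal F$. This row is the $v$-th unit vector, and the rows that belong to one set $F$ form a group. The number of rows and the number of nonzero entries are both $\sum_F|F|$.

\begin{proof}[Proof of Theorem~\ref{thm:cover}(i)]
At most $\Delta\sqrt n\le n/\log n$ sets have more than $\sqrt n$ elements. We enumerate all subfamilies of these sets that are pairwise disjoint, which costs a factor of at most $2^{n/\log n}\le2^{\varphi(\eta)n}$. If such a subfamily has union $X$, then the number of ways to complete it to a partition by smaller sets is
\[
  \topc\Bigl(x^X\prod_{F\in\mathcal F,\ |F|\le\sqrt n}(1+x^F)\Bigr).
\]
We represent the factor $x^X$ by $|X|\le n$ further rows in singleton groups and apply Corollary~\ref{cor:sparse}.
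\end{proof}

Let $\setcov(\mathcal F)$ be the minimum number of sets of $\mathcal F$ that cover $[n]$, or $\infty$ if there is no cover. The second part of Theorem~\ref{thm:cover} relies on the following sparsification.

\begin{lemma}[{\cite[Lemma~4.1]{KKN26}}]\label{lem:containers}
Let $\mathcal F$ be a family of $m$ subsets of $[n]$, each of size at most~$b$. Let $\ell$ be a positive integer with $\ell\le n/2b$, and let $g=(6n/b\ell)^b$. In time $2^{b\ell}g^{2\ell}(n+m)^{O(1)}$, one can list at most $g^\ell$ subfamilies $\mathcal F_i\subseteq\mathcal F$, each with at most $2g\ell$ sets, such that $\setcov(\mathcal F)=\min_i\setcov(\mathcal F_i)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:cover}(ii)]
Let $b=\lfloor\gamma\log n\rfloor$, so that $\mathcal F$ has $2^{O(\log^2n)}$ sets. Fix a constant $0<\eps\le1/2$ and apply Lemma~\ref{lem:containers} with $\ell=\lfloor\eps n/b\rfloor$. For large $n$, we have $b\ell\ge\eps n/2$ and hence $g\le(12/\eps)^b$. Both the running time and the number of subfamilies are thus $2^{O(\eps\log(1/\eps)n)}$. Each subfamily has total size at most $2g\ell b\le\Delta n$, where $\Delta=n^{\gamma\log(12/\eps)}$.

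For a subfamily $\mathcal F_i$, consider the polynomial
\[
  \topc\prod_{F\in\mathcal F_i}\Bigl(1+z\Bigl(\prod_{v\in F}(1+x_v)-1\Bigr)\Bigr)
\]
in the indeterminate $z$. Its coefficient of $z^j$ counts the ways to assign each element to a set that contains it such that exactly $j$ sets are used. So $\setcov(\mathcal F_i)$ is the least $j$ for which this coefficient is nonzero, or $\infty$ if there is no such $j$. The polynomial has degree at most $n$. We interpolate it from its values at $z=0,\dots,n$, and Corollary~\ref{cor:sparse} computes each value in time $2^{O(\varphi(\eta)n)}$, where $\eta=\gamma\log(12/\eps)+o(1)$. Choosing first $\eps$ and then $\gamma$ small enough gives the total time $O(c^n)$.
\end{proof}

\end{document}
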